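# Fully convex norms and normal structure in reflexive Banach spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a reflexive Banach space of density $\aleph_1$ that has no equivalent 2-rotund norm and no equivalent norm with normal structure. The first property gives a negative answer to a question of Milman, which Odell and Schlumprecht answered positively for separable spaces.

## 1. Introduction

The convexity that a Banach space can acquire by renorming is well understood at two extremes. By the Enflo–Pisier theorem, a uniformly convex norm is available exactly when the space is superreflexive [4, IV.4]. Locally uniformly convex norms are far more common: they exist on every reflexive space [23] and, by a theorem of Haydon [9], on every space whose dual norm is locally uniformly convex. Reflexivity lies between these extremes, and there is a natural convexity condition that one would expect to describe it. A norm is *2-rotund* (2R, or *fully 2-convex* [7]) if a sequence $(x_n)$ in the unit ball converges whenever
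$$\|x_m+x_n\|\to 2\qquad(m,n\to\infty).$$
Local uniform convexity holds one of the two points fixed, whereas here both move. Every Banach space with a 2R norm is reflexive.

In 1971 Milman [17] asked whether every reflexive space has an equivalent 2R norm. Odell and Schlumprecht [18] proved this for separable spaces. For general reflexive spaces, Hájek and Johanis [8] obtained a norm for which the sequences above converge weakly. Norm convergence has since been achieved in particular nonseparable spaces by Dilworth, Kutzarova and Motakis [5].

There is a parallel question about *normal structure*, the hypothesis of Kirk's fixed point theorem [12]. Every separable space can be renormed to have normal structure, since it has a norm that is uniformly convex in every direction [3, 24]. The space $c_0(\omega_1)$ cannot [15]. Kutzarova and Troyanski [13] found a reflexive space with no norm that is uniformly convex in every direction, but whether every reflexive space can be given normal structure seems to have remained open. We answer both questions.

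**Theorem A.** *There is a reflexive Banach space of density $\aleph_1$, with an unconditional basis, on which no equivalent norm is 2R and no equivalent norm has normal structure.*

No additional set-theoretic axiom is used. Every reflexive space can be renormed to have the fixed point property [6], and a recent preprint [19] asserts that no renorming is needed. Theorem A shows that such results cannot be obtained by renorming and applying Kirk's theorem.

In the space that we construct, separability is precisely what the positive results require.

**Theorem B.** *There is a reflexive space $Z$, with an unconditional basis of cardinality $\aleph_1$, such that the following are equivalent for every closed subspace $Y$ of $Z$:*

1. *$Y$ is separable;*
2. *$Y$ has an equivalent 2R norm;*
3. *$Y^*$ has an equivalent norm with normal structure.*

Both properties of norms pass to subspaces, so Theorem A follows on taking $Z\oplus Z^*$.

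In Section 2 we reduce Theorem B to a more precise statement about weakly null sequences. Section 3 contains the main construction, a compact family of finite subsets of $\omega_1$. The space is defined in Section 4 and its renormings are analysed in Section 5. Section 6 gives a complementary positive result.

Several ingredients are borrowed. Choosing vectors of nearly extremal norm is the idea behind James's non-distortion theorem [11]. The use of $\omega_1$ to make such an argument exact goes back at least to Partington [20] and is prominent in Haydon's work on trees [10]. The function $e$ of Section 3 and its unboundedness are standard [22], and compact families on uncountable cardinals have been used in Banach space theory by Lopez-Abad and Todorčević [16], among others. The new ingredient is the family itself. It is compact, yet sufficiently closed under unions for James's argument to run inside a reflexive space.

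## 2. Preliminaries

All spaces are real. For $k\ge2$, a norm is *$k$R* if a sequence $(x_n)$ in the unit ball converges whenever $\|x_{n_1}+\dots+x_{n_k}\|\to k$ as $n_1,\dots,n_k\to\infty$.

Let $C$ range over the bounded closed convex sets with more than one point. A norm has *normal structure* if each $C$ contains a point $x$ with $\sup_{z\in C}\|z-x\|<\operatorname{diam}C$. It has the weaker property of *asymptotic normal structure* [1] if, for each $C$ and each sequence $(z_k)$ in $C$ with $\|z_{k+1}-z_k\|\to0$, some $x\in C$ satisfies $\liminf\|z_k-x\|<\operatorname{diam}C$.

A nonempty family $\mathcal S$ of finite subsets of a set is *hereditary* if it is closed under taking subsets. We call it *compact* if it is hereditary and no infinite set has all its finite subsets in $\mathcal S$. Examples on $\mathbb N=\{1,2,\dots\}$ are the family of sets with at most $k$ elements and the Schreier families of every countable order.

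**Theorem C.** *There is a reflexive space $Z$, with a 1-unconditional basis indexed by $\omega_1$, that has the following property. Let $Y$ be a nonseparable closed subspace of $Z$ and let $\mathcal S$ be a compact family on $\mathbb N$.*

(a) *For every equivalent norm $|\cdot|$ on $Y$ there is a weakly null sequence $(x_n)$ in $Y$ such that $|x_n|\to1$ and*
$$\Big|\sum_{n\in A}a_nx_n\Big|\ge\sum_{n\in A}|a_n|\qquad(A\in\mathcal S,\ a_n\in\mathbb R).$$

(b) *For every equivalent norm $|\cdot|$ on $Y^*$ there is a weakly null sequence $(y_n)$ in $Y^*$ such that $|y_n|\to1$ and*
$$\Big|\sum_{n\in A}a_ny_n\Big|\le\max_{n\in A}|a_n|\qquad(\emptyset\ne A\in\mathcal S,\ a_n\in\mathbb R).$$

In particular, every renorming of $Z\oplus Z^*$ has spreading models isometric to $\ell_1$ and to $c_0$. For a separable space, Odell and Schlumprecht [18] showed that these two properties force the space to contain $\ell_1$ and $c_0$, respectively.

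**Corollary.** *Let $Y$ be a nonseparable closed subspace of $Z$. No equivalent norm on $Y$ is $k$R, for any $k\ge 2$. No equivalent norm on $Y^*$ has normal structure, or even asymptotic normal structure.*

*Proof.* Apply (a) to the family of sets with at most $k$ elements. The sequence $(x_n/|x_n|)$ satisfies the hypothesis in the definition of $k$R. It is normalized and weakly null, so it does not converge.

Now apply (b) to the family of sets with at most four elements. Put
$$P=\{y_n,\ y_n+y_{n+1}:n\in\mathbb N\},\qquad C=\overline{\operatorname{conv}}\,P.$$
The difference of two points of $P$ is a combination of at most four of the $y_n$, with coefficients in $[-1,1]$. Hence $\operatorname{diam}C\le1$.

Let $(z_k)$ run along the whole polygonal path with vertices $y_1,\ y_1+y_2,\ y_2,\ y_2+y_3,\dots$, with $|z_{k+1}-z_k|\to0$. We can write $z_k=y_n+ty_m$, where $|m-n|=1$, $0\le t\le1$, and $n\to\infty$ as $k\to\infty$. If $x\in\operatorname{conv}P$, then (b) and convexity give $|y_n-ty_m+x|\le1$ for all large $k$. For those $k$,
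$$|z_k-x|\ge2|y_n|-|y_n-ty_m+x|\ge2|y_n|-1.$$
It follows that $\operatorname{diam}C=1$ and that $|z_k-x|\to1$ for every $x\in C$. ∎

The Corollary gives the implications (2)⇒(1) and (3)⇒(1) of Theorem B. The converse implications are the separable results [18] and [3, 24]. So Theorems A and B will be proved once we have Theorem C.

We end this section with the positive result, which is independent of the rest of the paper. Given a bounded closed convex set $C$ and $\epsilon>0$, remove from $C$ all slices $\{x\in C:f(x)>t\}$ of diameter at most $\epsilon$. Start with $C_{\epsilon,0}=B_X$ and iterate this operation, taking intersections at limit ordinals. This produces closed, convex, symmetric sets $C_{\epsilon,\alpha}$. The space $X$ has *countable dentability index* if, for each $\epsilon$, one of these sets with $\alpha<\omega_1$ is empty. Separable reflexive spaces and superreflexive spaces have this property; see [14], where the index is used to construct locally uniformly convex norms.

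**Theorem D.** *A reflexive space with countable dentability index has an equivalent norm with normal structure.*

## 3. Admissible subsets of $\omega_1$

For each $\beta<\omega_1$ fix an injection $\alpha\mapsto e(\alpha,\beta)$ of $\{\alpha:\alpha<\beta\}$ into $\mathbb N$. For nonempty sets of ordinals, $F<G$ means that every element of $F$ is smaller than every element of $G$. We interpret $\zeta<F$ in the same way.

Let $F,G$ be nonempty finite subsets of $\omega_1$ and let $\zeta<\omega_1$. We write $F\prec_\zeta G$ if $\zeta<F<G$ and
$$e(\alpha,\beta)\ge\max\{\#G,\ e(\zeta,\beta)\}\qquad\text{for all }\alpha\in F,\ \beta\in G.$$
We define families $\mathcal C_\eta$ $(\eta<\omega_1)$ of finite subsets of $\omega_1$ simultaneously, by recursion on the number of elements.

- A set with at most one element belongs to every $\mathcal C_\eta$.
- A larger set $H$ belongs to $\mathcal C_\eta$ if, for some $\zeta\ge\eta$, we can write $H=F\cup G$ with $F,G\in\mathcal C_{\zeta+1}$ and $F\prec_\zeta G$.

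The families $\mathcal C_\eta$ decrease as $\eta$ increases. Members of $\mathcal C_0$ will be called *admissible*. Informally, each union lowers an ordinal, and each pair of points allows only finitely many choices for that ordinal and for the size of the set being added.

**Lemma 3.1.** *Each $\mathcal C_\eta$ is hereditary.*

*Proof.* We use induction on $\#H$, for all $\eta$ at once. Let $H=F\cup G\in\mathcal C_\eta$ be as in the definition, and let $H'\subseteq H$. By the inductive hypothesis, $F'=F\cap H'$ and $G'=G\cap H'$ belong to $\mathcal C_{\zeta+1}$. If one of them is empty, then $H'\in\mathcal C_{\zeta+1}\subseteq\mathcal C_\eta$. Otherwise $F'\prec_\zeta G'$, and again $H'\in\mathcal C_\eta$. ∎

**Lemma 3.2.** *The family of admissible sets is compact.*

*Proof.* Suppose that $\gamma_0<\gamma_1<\cdots$ and that every $H_n=\{\gamma_0,\dots,\gamma_n\}$ is admissible. Call a finite sequence $(n_1,\zeta_1),\dots,(n_d,\zeta_d)$ a *chain* if
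$$0=n_0<n_1<\dots<n_d,\qquad\zeta_1>\zeta_2>\dots>\zeta_d,$$
and $H_{n_{i-1}}\prec_{\zeta_i}H_{n_i}\setminus H_{n_{i-1}}$ for $1\le i\le d$. The chains, including the empty one, form a tree under extension.

We claim that if $n\ge1$ and $H_n\in\mathcal C_\eta$, then some chain ends in a pair $(n,\zeta)$ with $\zeta\ge\eta$. By definition there are $m<n$ and $\zeta\ge\eta$ with $H_m\in\mathcal C_{\zeta+1}$ and $H_m\prec_\zeta H_n\setminus H_m$. If $m=0$, the single pair $(n,\zeta)$ is a chain. If $m\ge1$, induction on $n$ gives a chain ending in $(m,\zeta')$ with $\zeta'>\zeta$, and we append $(n,\zeta)$. This proves the claim, so the tree is infinite.

The tree is also finitely branching. Indeed, suppose that $(n,\zeta)$ can be appended to a chain of length $d\ge0$, and put $\beta=\gamma_{n_d+1}$. Then
$$n-n_d\le e(\gamma_0,\beta)\qquad\text{and}\qquad e(\zeta,\beta)\le e(\gamma_0,\beta),$$
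which leaves finitely many possibilities for $n$ and $\zeta$. By König's lemma there is an infinite branch. This gives an infinite decreasing sequence of ordinals, a contradiction. ∎

We next show that admissible unions are nevertheless plentiful. A family of finite subsets of $\omega_1$ will be called *large* if it is uncountable and its members are nonempty and pairwise disjoint. For any $\xi<\omega_1$, all but countably many members of a large family lie above $\xi$.

**Lemma 3.3.** *Let $\mathcal A_n$ be large families and $N_n$ positive integers $(n\in\mathbb N)$. There exist $F_n\in\mathcal A_n$ with $F_1<F_2<\cdots$ such that*
$$e(\alpha,\beta)\ge N_n\qquad\text{whenever }m<n,\ \alpha\in F_m,\ \beta\in F_n.$$

*Proof.* For $F\in\mathcal A_1$ and $n>1$, let $\mathcal A_n(F)$ consist of those $G\in\mathcal A_n$ such that $F<G$ and $e\ge N_n$ on $F\times G$.

Fix $n>1$. We claim that $\mathcal A_n(F)$ is countable for only finitely many $F$. Otherwise, take infinitely many such sets $F^1,F^2,\dots$. Choose $G\in\mathcal A_n$ lying above all of them and belonging to none of the families $\mathcal A_n(F^i)$. The set
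$$\{\alpha:\ \alpha<\beta\text{ and }e(\alpha,\beta)<N_n\text{ for some }\beta\in G\}$$
is finite, so it misses some $F^i$. But then $G\in\mathcal A_n(F^i)$, a contradiction.

Since $\mathcal A_1$ is uncountable, we can therefore choose $F_1\in\mathcal A_1$ so that $\mathcal A_n(F_1)$ is large for every $n>1$. Replace each $\mathcal A_n$ by $\mathcal A_n(F_1)$, choose $F_2$ in the same way, and continue. ∎

If $\mathcal S$ is a compact family on $\mathbb N$, the formula
$$r(A)=\sup\{r(A\cup\{n\})+1:\ A<\{n\},\ A\cup\{n\}\in\mathcal S\}$$
defines a countable ordinal $r(A)$ for each $A\in\mathcal S$, by well-founded recursion. Here the condition $A<\{n\}$ is void when $A=\emptyset$. We write $\theta(\mathcal S)=r(\emptyset)$.

**Proposition 3.4.** *Let $\mathcal S$ be a compact family on $\mathbb N$, let $\theta=\theta(\mathcal S)$ and let $\eta<\omega_1$. Suppose that $\mathcal A_n\subseteq\mathcal C_{\eta+\theta}$ is a large family for each $n$. Then there exist $F_n\in\mathcal A_n$ with $F_1<F_2<\cdots$ such that*
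$$\bigcup_{n\in A}F_n\in\mathcal C_\eta\qquad\text{for every }A\in\mathcal S.$$

*Proof.* We may assume that all members of the families $\mathcal A_n$ lie above $\eta+\theta$. For $G\in\mathcal A_n$, let $N_n(G)$ be the largest of the finitely many integers
$$\#G,\qquad e(\eta+r(A),\beta)\quad(\beta\in G,\ A\in\mathcal S,\ A\subseteq\{1,\dots,n\}).$$
After passing to uncountable subfamilies, we may assume that $N_n(G)$ has a constant value $N_n$ on $\mathcal A_n$. Choose the sets $F_n$ by Lemma 3.3, and write $F_A=\bigcup_{n\in A}F_n$.

We show by induction on $\#A$ that $F_A\in\mathcal C_{\eta+r(A)}$ for all $A\in\mathcal S$. This is clear when $\#A\le1$, since $r(A)\le\theta$. Otherwise put
$$n=\max A,\qquad A'=A\setminus\{n\},\qquad\zeta=\eta+r(A).$$
We have $r(A)<r(A')\le\theta$, so both $F_{A'}$ and $F_n$ belong to $\mathcal C_{\zeta+1}$. Also $\zeta<F_{A'}<F_n$, and
$$e(\alpha,\beta)\ge N_n\ge\max\{\#F_n,\ e(\zeta,\beta)\}\qquad(\alpha\in F_{A'},\ \beta\in F_n).$$
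Thus $F_{A'}\prec_\zeta F_n$, and so $F_A\in\mathcal C_\zeta$. ∎

Uncountability is essential in this proof. It lets us fix the sizes of all the later sets before the first one is chosen.

## 4. Construction of the space

Let $W$ be the set of functions $x:\omega_1\to[-1,1]$ whose support is admissible. If $x$ is in the pointwise closure of $W$, then every finite subset of its support is admissible, by Lemma 3.1. So $x\in W$, by Lemma 3.2. Thus $W$ is a bounded, pointwise compact subset of $c_0(\omega_1)$, and hence is weakly compact. By Krein's theorem, so is its closed convex hull $V$.

We use the interpolation lemma of Davis, Figiel, Johnson and Pełczyński [2, Lemma 1]. Let $\|\cdot\|_n$ be the Minkowski functional of $2^nV+2^{-n}B_{c_0(\omega_1)}$, and put
$$R=\Big\{x\in c_0(\omega_1):\ \|x\|^2=\sum_{n=1}^\infty\|x\|_n^2<\infty\Big\}.$$
The lemma says that $R$ is a Banach space whose unit ball contains $V$, and that $R$ is reflexive because $V$ is weakly compact.

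Each $\|\cdot\|_n$ is equivalent to the supremum norm and does not increase under multiplication by a function with values in $[-1,1]$. By dominated convergence, the unit vectors $u_\gamma$ $(\gamma<\omega_1)$ therefore form a 1-unconditional basis of $R$. Since $W\subseteq B_R$, we have
$$\Big\|\sum_{\gamma\in F}a_\gamma u_\gamma\Big\|\le\max_{\gamma\in F}|a_\gamma|\qquad\text{for every nonempty admissible }F.\tag{1}$$

We set $Z=R^*$ and identify $Z^*$ with $R$. By reflexivity, the coordinate functionals form a 1-unconditional basis of $Z$. In particular, each $z\in Z$ has countable support $\{\gamma:u_\gamma(z)\ne0\}$. In both $R$ and $Z$, a bounded sequence of disjointly supported vectors is weakly null.

**Lemma 4.1.** *Let $Y$ be a nonseparable closed subspace of $Z$. There are an uncountable set $\Gamma\subseteq\omega_1$, a number $\delta>0$ and disjointly supported unit vectors $w_\gamma\in Y$ $(\gamma\in\Gamma)$ with the following property. If $w_\gamma^*$ denotes the restriction of $u_\gamma$ to $Y$, then for every nonempty admissible $F\subseteq\Gamma$,*
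$$\delta\sum_{\gamma\in F}|a_\gamma|\le\Big\|\sum_{\gamma\in F}a_\gamma w_\gamma\Big\|\le\sum_{\gamma\in F}|a_\gamma|,$$
$$\delta\max_{\gamma\in F}|a_\gamma|\le\Big\|\sum_{\gamma\in F}a_\gamma w^*_\gamma\Big\|\le\max_{\gamma\in F}|a_\gamma|.$$

*Proof.* Let $\xi<\omega_1$. The functionals $u_\gamma$ $(\gamma<\xi)$ do not separate the points of $Y$. If they did, reflexivity would make their restrictions linearly dense in $Y^*$, and $Y$ would be separable. So $Y$ contains a unit vector supported in $[\xi,\omega_1)$.

By recursion we obtain $\aleph_1$ disjointly supported unit vectors in $Y$. Index each of them by a point $\gamma$ of its support, and choose its sign so that $u_\gamma(w_\gamma)>0$. For some $\delta>0$, we have $u_\gamma(w_\gamma)\ge\delta$ for all $\gamma$ in an uncountable set $\Gamma$. Note that $u_\gamma(w_{\gamma'})=0$ for distinct $\gamma,\gamma'\in\Gamma$.

The two upper estimates follow from the triangle inequality and from (1), respectively. For the first lower estimate, apply the functional $\sum_{\gamma\in F}(\operatorname{sign}a_\gamma)u_\gamma$, which has norm at most one by (1). For the second, evaluate at each $w_\gamma$. ∎

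## 5. Stabilizing an equivalent norm

We now prove Theorem C. Fix $Y$ and $\mathcal S$, put $\theta=\theta(\mathcal S)$, and take $\Gamma$, $w_\gamma$ and $w_\gamma^*$ from Lemma 4.1. We shall use the fact that a monotone real function on $\omega_1$ is eventually constant.

*Proof of* (a). Let $|\cdot|$ be an equivalent norm on $Y$. For $\eta,\xi<\omega_1$ define
$$c(\eta,\xi)=\inf\Big\{\Big|\sum_{\gamma\in F}a_\gamma w_\gamma\Big|:\ F\in\mathcal C_\eta,\ \ F\subseteq\Gamma\cap[\xi,\omega_1),\ \ \sum_{\gamma\in F}|a_\gamma|=1\Big\}.$$
Singletons are always allowed in this infimum, so Lemma 4.1 shows that these numbers lie between two positive constants. They are nondecreasing in each variable.

The function $\eta\mapsto c(\eta,\eta)$ is eventually constant. Hence there are $\eta<\omega_1$ and $c>0$ such that
$$c(\eta',\xi)=c\qquad\text{whenever }\eta',\xi\ge\eta.\tag{2}$$

Fix $n$. By (2), we have $c(\eta+\theta,\xi)=c$ for every $\xi\ge\eta$. A recursion of length $\omega_1$ therefore produces a large family $\mathcal A_n\subseteq\mathcal C_{\eta+\theta}$ of subsets of $\Gamma\cap[\eta,\omega_1)$, together with vectors
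$$x_{n,F}=\sum_{\gamma\in F}b_\gamma^{n,F}w_\gamma\qquad(F\in\mathcal A_n),$$
such that
$$\sum_{\gamma\in F}|b_\gamma^{n,F}|=1,\qquad c\le|x_{n,F}|<c+1/n.$$

Choose $F_n\in\mathcal A_n$ by Proposition 3.4, and put $x_n=c^{-1}x_{n,F_n}$. Then $|x_n|\to1$. The $x_n$ are bounded and disjointly supported, so they are weakly null.

Let $A\in\mathcal S$ and $\sum_{n\in A}|a_n|=1$. The vector $\sum_{n\in A}a_nx_{n,F_n}$ is a combination of the $w_\gamma$ whose coefficients have absolute sum $1$. Its index set $\bigcup_{n\in A}F_n$ belongs to $\mathcal C_\eta$ and is contained in $\Gamma\cap[\eta,\omega_1)$. Its norm is therefore at least $c(\eta,\eta)=c$. Thus $|\sum_{n\in A}a_nx_n|\ge1$, and (a) follows by homogeneity. ∎

*Proof of* (b). Let $|\cdot|$ be an equivalent norm on $Y^*$, and define
$$d(\eta,\xi)=\sup\Big\{\Big|\sum_{\gamma\in F}a_\gamma w^*_\gamma\Big|:\ F\in\mathcal C_\eta,\ \ F\subseteq\Gamma\cap[\xi,\omega_1),\ \ |a_\gamma|\le1\Big\}.$$
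By Lemma 4.1 these numbers lie between two positive constants, and they are nonincreasing in each variable. So there are $\eta<\omega_1$ and $d>0$ with $d(\eta',\xi)=d$ whenever $\eta',\xi\ge\eta$.

For each $n$ we obtain, as before, a large family $\mathcal A_n\subseteq\mathcal C_{\eta+\theta}$ of subsets of $\Gamma\cap[\eta,\omega_1)$, and vectors
$$y_{n,F}=\sum_{\gamma\in F}b_\gamma^{n,F}w^*_\gamma\qquad(F\in\mathcal A_n),$$
such that
$$|b_\gamma^{n,F}|\le1,\qquad d-1/n<|y_{n,F}|\le d.$$

Choose $F_n\in\mathcal A_n$ by Proposition 3.4, and put $y_n=d^{-1}y_{n,F_n}$. Then $|y_n|\to1$. By (1), the $y_n$ are restrictions to $Y$ of bounded, disjointly supported vectors of $R$, so they are weakly null.

Let $A\in\mathcal S$ and $|a_n|\le1$. The vector $\sum_{n\in A}a_ny_{n,F_n}$ is a combination of the $w_\gamma^*$ with coefficients in $[-1,1]$. Its index set belongs to $\mathcal C_\eta$ and is contained in $\Gamma\cap[\eta,\omega_1)$. Its norm is therefore at most $d(\eta,\eta)=d$, which gives (b). ∎

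This completes the proofs of Theorems A, B and C.

## 6. Spaces with countable dentability index

We finish with the proof of Theorem D. Let $(X,\|\cdot\|)$ be reflexive with countable dentability index. Consider the Minkowski functionals of the sets
$$C_{1/k,\alpha}+j^{-1}B_X\qquad(j,k\in\mathbb N,\ C_{1/k,\alpha}\ne\emptyset).$$
These form a countable family $(q_i)$ of equivalent norms. Choose $\lambda_i>0$ so small that
$$|x|^2=\sum_i\lambda_iq_i(x)^2$$
defines an equivalent norm, with the series converging uniformly on bounded sets.

Suppose that $|\cdot|$ does not have normal structure. By the Brodskii–Milman criterion (see [21]), there is a bounded sequence $(y_n)$, of $|\cdot|$-diameter $D>0$, such that the distance from $y_{n+1}$ to $\operatorname{conv}\{y_1,\dots,y_n\}$ tends to $D$. Consequently $|y_n-x|\to D$ for every $x$ in the closed convex hull $H$ of the sequence.

After passing to a subsequence, translating and rescaling, we may assume that $(y_n)$ is weakly null and that $\|y_n\|\le1$. In particular $0\in H$. Since $H$ is separable, we may also assume that
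$$\Lambda_i(x)=\lim_nq_i(y_n-x)$$
exists for all $i$ and all $x\in H$.

The functions $\Lambda_i$ are convex and nonnegative, and $\sum_i\lambda_i\Lambda_i^2=D^2$ on $H$. For $x\in H$ we therefore have
$$0=\sum_i\lambda_i\Big(\tfrac12\Lambda_i(0)^2+\tfrac12\Lambda_i(x)^2-\Lambda_i(\tfrac12x)^2\Big)\ge\tfrac14\sum_i\lambda_i\big(\Lambda_i(0)-\Lambda_i(x)\big)^2.$$
Taking $x=y_m$ gives
$$\lim_nq_i(y_m-y_n)=\lim_nq_i(y_n)\qquad\text{for all }i\text{ and }m.\tag{3}$$

Since $|y_n|\to D$, we can choose $\epsilon=1/k<\liminf\|y_n\|$. We show by transfinite induction that every $y_m$ belongs to every $C_{\epsilon,\alpha}$. This holds for $\alpha=0$, and limit ordinals present no difficulty.

Suppose that it holds for $\alpha$, and fix $m$. Applying (3) to the Minkowski functional of $C_{\epsilon,\alpha}+j^{-1}B_X$ shows that
$$\limsup_n\operatorname{dist}_{\|\cdot\|}(y_m-y_n,\ C_{\epsilon,\alpha})\le1/j\qquad\text{for every }j.$$
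So there are $z_n\in C_{\epsilon,\alpha}$ with $\|z_n-(y_m-y_n)\|\to0$. These points converge weakly to $y_m$, while $\liminf\|z_n-y_m\|>\epsilon$. Hence every slice of $C_{\epsilon,\alpha}$ containing $y_m$ has diameter greater than $\epsilon$, and $y_m\in C_{\epsilon,\alpha+1}$.

It follows that no $C_{\epsilon,\alpha}$ is empty, contrary to hypothesis. ∎
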